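# Privacy amplification from polylogarithmic local entropy, and low-error two-source extractors near entropy √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time, three-round protocol for privacy amplification against an active adversary that uses no uniform random bits. The shared secret and the two local sources each need only min-entropy $\mathrm{polylog}(n/\varepsilon)$, where $\varepsilon$ is the error. The entropy loss is $O(\log(n/\varepsilon))$. Two rounds suffice at min-entropy $\sqrt n\,\mathrm{polylog}(n/\varepsilon)$. For this we construct a polynomial-time two-source extractor with error $\varepsilon$ at that entropy.

## 1. Introduction

Logarithms are base 2. Throughout, $n\ge4$ and $\ell\ge\log n$ are integers. For a smaller security parameter $s$, take $\ell=s+\lceil\log n\rceil$. A *$k$-source* is a random variable on $\{0,1\}^n$ with min-entropy at least $k$. *Explicit* means computable in time $\mathrm{poly}(n)$. The letter $U$ denotes an independent uniform string.

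### The model

Alice holds $(W,X)$ and Bob holds $(W,Y)$, where $W,X,Y$ are independent $n$-bit sources. They have no other randomness. An unbounded adversary, Eve, controls the channel. A round is one message. Each party outputs a key or rejects.

Following [DLWZ11], a protocol has *error* $\varepsilon$ if the following hold.

- **Correctness.** If Eve is passive, then on every input both parties output the same key.
- **Robustness.** The probability that both parties accept with different keys is at most $\varepsilon$.
- **Secrecy.** For each party, the pair (output, Eve's view) is $\varepsilon$-close to the pair in which the key, if there is one, is replaced by $U$.

### Previous results

Li [Li10] asked how little local randomness suffices. He showed that $O(\ell)$ *uniform* bits give error $2^{-\ell}$ when $W$ has entropy $n^{\Omega(1)}$. The uniform case has since been settled asymptotically by the protocol of Dodis and Wichs [DW09] with the non-malleable extractor of [Li23].

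For *weak* local sources of entropy $\delta n$ and a shared $k$-source, [Li10] obtained error $1/\mathrm{poly}(k)$ and asked for $2^{-k^{\Omega(1)}}$. That paper also observed that a strong two-source extractor reduces the weak case to the uniform case. The table includes what this reduction gives with later extractors. Here $\delta,\gamma>0$ are arbitrarily small constants.

| Result or extractor used | Local entropy | Shared entropy $k$ | Error | Rounds |
|---|---|---|---|---|
| [Li10], with [Raz05, Li23] | $(\frac12+\delta)n$ | $\ge\mathrm{polylog}\,n$ | $2^{-\Omega(k)}$ | 2 |
| [Li10] | $\delta n$ | $\ge\mathrm{polylog}\,n$ | $1/\mathrm{poly}(k)$ | $\Theta(\log k)$ |
| [CZ19, Li16] | $\mathrm{polylog}\,n$ | $\ge\mathrm{polylog}\,n$ | $1/\mathrm{poly}(n)$ | 2 |
| [Li26] | $\delta n$ | $\delta n$ | $2^{-\Omega(n)}$ | 2 |
| [Li26] | $O(n/\log n)$ | $O(n/\log n)$ | $2^{-n^{1/2-\gamma}}$ | 2 |
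| Doron–Goodman | $n^{1-\alpha}$ | $n^{1-\alpha}$ | $2^{-n^{\Omega(1)}}$ | 2 |
| **Theorem 1** | $k$ | $\ge\mathrm{polylog}\,n$ | $2^{-k^{\Omega(1)}}$ | 3 |
| **Theorem 2** | $n^{1/2+\gamma}$ | $n^{1/2+\gamma}$ | $2^{-n^{\Omega(\gamma)}}$ | 2 |

The Doron–Goodman extractor works for some constant $\alpha>0$. I know it only from its description in [Li26], and I do not know the value of $\alpha$. At polylogarithmic entropy, negligible error was known for three-source extractors [Li15] and for two-source condensers [BCDT19].

### New results

There is an absolute constant $C$ for which the following hold.

**Theorem 1.** Let $\ell^C\le k\le n$. There is an explicit three-round protocol with error $2^{-\ell}$ whenever $W$ is a $k$-source and $X,Y$ are $\ell^C$-sources. Its key length is $k-O(\ell)$ and its communication is $O(\ell\log k)$. Alternatively, the key length is $0.99k-O(\ell)$ and the communication is $O(\ell)$.

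**Theorem 2.** Theorem 1 holds with two rounds if both occurrences of $\ell^C$ are replaced by $\sqrt n\,\ell^C$.

**Theorem 3.** Let $\sqrt n\,\ell^C\le k\le n$. There is an explicit $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^\ell$ with the following property. For independent $k$-sources $X,Y$, the pair $(F(X,Y),X)$ is $2^{-\ell}$-close to $(U,X)$, and $(F(X,Y),Y)$ is $2^{-\ell}$-close to $(U,Y)$.

Theorem 1 answers the question of [Li10], and it lowers the local entropy needed for negligible error from polynomial to polylogarithmic. Theorem 3 with $\ell=\lceil\log^2n\rceil$ gives negligible error at entropy $\sqrt n\,\mathrm{polylog}\,n$.

We do not reach the non-explicit entropy bound $O(\ell)$, and at linear entropy [Li26] has smaller error. Section 7 shows that removing the third round from Theorem 1 would give negligible-error two-source extractors for polylogarithmic entropy, which we leave open.

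### Ideas and credit

As in Chattopadhyay and Zuckerman [CZ19], one source samples seeds for a non-malleable extractor applied to the other, and we analyse the resulting bits with Braverman's theorem. The bits elect a small committee by a veto rule reminiscent of Ajtai and Linial [AL93]. Taking XORs over several seeds comes from [BDT17].

Bits produced by bad seeds can influence the election with probability $1/\mathrm{poly}(n)$. The new step is to show that this influence does not bias the output. Each election outcome is approximated by a polynomial of degree about $\sqrt n$ in all the bits, good or bad. This uses the approximate degree of OR, the saving behind the quantum disjointness protocol of [BCW98]. The committee then outputs strings from a second non-malleable extractor, whose error is small enough to make them uncorrelated with every monomial of that degree.

The three-round protocol uses the known principle that authentication tolerates a small entropy deficiency (see [DY13]).

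## 2. Tools

A function $E(y,s)$ is a *$t$-non-malleable $(k,\delta)$-extractor* if the following holds for every $k$-source $Y$ and all fixed-point-free maps $\theta_1,\dots,\theta_t$ on seeds. For an independent uniform seed $S$, the output $E(Y,S)$ is $\delta$-close to uniform jointly with $S$ and all the $E(Y,\theta_i(S))$. The case $t=0$ is a *strong extractor*. Truncating the output preserves these properties.

We use six published results.

**(T1)** [GUV09] If $k$ is at least a large constant times $\log(n/\delta)$, there is an explicit strong $(k,\delta)$-extractor with seed length $O(\log(n/\delta))$ and output length at least $0.99k$. There is also one with seed length $O(\log k\cdot\log(n/\delta))$ and output length $k-O(\log(n/\delta))$.

**(T2)** [GUV09, Theorem 3.3, with $h=2$] For a power of two $Q$ and an integer $\mu$, there is a polynomial-time map $\Gamma:\{0,1\}^n\times\mathbb F_Q\to\mathbb F_Q^{\mu+1}$ such that $|\Gamma(S\times\mathbb F_Q)|\ge(Q-n\mu)|S|$ whenever $|S|\le2^\mu$.

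**(T3)** [Li17, Theorem 8.7] There is an explicit one-bit $t$-non-malleable extractor with error $\delta$ whose seed length and entropy requirement are
$$O\big(t^2(\log n+\log(t/\delta)\log\log(t/\delta))\big).$$

**(T4)** [Li23] There is an explicit 1-non-malleable extractor with error $\delta$, output length $v$, seed length $O(\log(n/\delta))$ and entropy requirement $O(v+\log(n/\delta))$. In both (T3) and (T4), the seed has at least $\log(1/\delta)$ bits.

**(T5)** [Bra10, with the duality of [Baz09]] Let $f$ be computed by an unbounded fan-in Boolean circuit of depth at most 4 and size at most $s$. There are real polynomials $f^-\le f\le f^+$ on the cube, of degree $(\log(s/\eta))^{O(1)}$, with $\mathbb E_U[f^+-f^-]\le\eta$.

**(T6)** [BCWZ99] NOR on $R$ bits is approximated pointwise within $\eta$ by a polynomial of degree $O(\sqrt{R\log(1/\eta)})$ that takes values in $[0,1]$ on the cube.

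We also use two standard facts. The *bias* of a bit $Z$ is $|\mathbb E(-1)^Z|$.

**(F1)** Suppose $Z$ has $a$ bits and $H_\infty(Y)\ge k+a+\log(1/\delta)$. Except with probability $\delta$ over $z\sim Z$, the variable $(Y\mid Z=z)$ is a $k$-source. So any of the $(k,\delta)$-extractors above has error at most $2\delta$ jointly with $Z$, provided its seed is independent of $(Y,Z)$.

**(F2)** Suppose every nonempty parity of an $m$-bit variable has bias at most $\gamma$. Then the variable is $2^{m/2}\gamma$-close to uniform, and each value has probability at most $2^{-m}+\gamma$.

## 3. Two lemmas

The first lemma is a form of the good-seed argument of [CZ19].

**Lemma 4.** Let $1\le t\le n$ and $\log n\le\lambda\le n$ be integers. There is $\kappa_0=O(t^2\lambda\log n)$ such that, if $\kappa_0\le n$, there is an explicit bit $e(y,s,a)$ with the following property. Its seed $s$ has length $d\in[\lambda,\kappa_0]$, and its *label* $a$ has length $\lambda$.

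For every $\kappa_0$-source $Y$ and every $\varphi:\{0,1\}^n\to\{\pm1\}$, there is a set $T(Y,\varphi)\subseteq\{0,1\}^d$ of density at most $2^{-\lambda}$ such that
$$\Big|\mathbb E\Big[\varphi(Y)\,(-1)^{\sum_{i=1}^r e(Y,s_i,a_i)}\Big]\Big|\le2^{-\lambda}$$
whenever $r\le t$, the labels $a_i$ are distinct, and some $s_i\notin T(Y,\varphi)$.

*Proof.* Take $E$ from (T3) with error $\delta=2^{-3\lambda-2}$. Split its seed as $(s,a)$ and put $e(y,s,a)=E(y,(s,a))$. Choose $\kappa_0$ large enough for (F1) with $Z=\varphi(Y)$.

Call a full seed $\sigma$ *bad* if there are at most $t$ seeds $\sigma_i\ne\sigma$ with
$$\big|\mathbb E\big[\varphi(Y)(-1)^{E(Y,\sigma)+\sum_iE(Y,\sigma_i)}\big]\big|>2^{-\lambda}.$$
Choose $t$ fixed-point-free maps whose values at each bad seed include its witnesses $\sigma_i$. For a bad $\sigma$, the bit $E(Y,\sigma)$ is more than $2^{-\lambda-1}$-far from uniform jointly with $\varphi(Y)$ and the tampered outputs.

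The average of this distance over $\sigma$ is at most $2\delta$. So at most a $2^{-2\lambda}$ fraction of full seeds are bad. Let $T(Y,\varphi)$ consist of those $s$ for which $(s,a)$ is bad for some $a$. Its density is at most $2^{-\lambda}$. Distinct labels give distinct full seeds, so the claimed bound holds. ∎

**Lemma 5.** There is a constant integer $C_1$ with the following property. Let $\log n\le d\le n/C_1$ and $n^{-2}\le\beta\le1/2$. There are explicit maps $s_1,\dots,s_R:\{0,1\}^n\to\{0,1\}^d$, where $R$ is a power of two and $n\le R\le n(d/\beta)^{O(1)}$, such that for every $T\subseteq\{0,1\}^d$ of density at most $\beta/2$, fewer than $2^{C_1d}$ strings $x$ satisfy
$$|\{i:s_i(x)\in T\}|>\beta R.$$
By repeating the maps, $R$ can be increased to any larger power of two.

*Proof.* Use (T2) with $\mu=C_1d$, and let $Q$ be the least power of two that is at least $4n\mu/\beta$. Suppose $x$ is uniform on a set of size $2^\mu$. Then $\Gamma(x,U)$ takes at least $(1-\beta/4)Q2^\mu$ values. Hence it is $\beta/4$-close to having min-entropy at least $\mu$.

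The string $\Gamma(x,U)$ has $O(d^2)$ bits. Apply (T1) to it with error $\beta/4$, output length $d$ and seed length $O(\log(d/\beta))$. Let $s_i(x)$ be the result, where $i$ ranges over pairs of seeds for the two stages. Then $R=Q\,(d/\beta)^{O(1)}$.

For uniform $i$, the string $s_i(x)$ is $\beta/2$-close to uniform, so it lies in $T$ with probability at most $\beta$. Thus there cannot be $2^\mu$ strings satisfying the displayed inequality. ∎

## 4. The main construction

**Theorem 6.** There is an absolute constant $c$ such that the following holds for every $m\le\ell^2$. Put $\kappa=\lceil\ell^c\rceil$ in case (a) and $\kappa=\lceil\sqrt n\,\ell^c\rceil$ in case (b), and assume $\kappa\le n$.

In each case there is an explicit $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m$ such that, for every $\kappa$-source $Y$, all but at most $2^\kappa$ strings $x$ satisfy the corresponding statement.

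**(a)** For every $\psi:\{0,1\}^m\to[0,1]$,
$$\mathbb E\,\psi(F(x,Y))\le2^{c\ell}\,\mathbb E\,\psi(U)+4\cdot2^{-\ell}.$$

**(b)** Every nonempty parity of $F(x,Y)$ has bias at most $5\cdot2^{-\ell}$.

Part (a) is a condenser of the kind first built in [BCDT19]. We prove it in the form we need. Part (b) is the main new ingredient.

Since $2^c\le\ell^c\le n$ and $c$ is chosen last, we may assume that $n$ is large and that each fixed polynomial in $\ell$ below is at most $n$.

### 4.1 Parameters

The parameters are chosen in the following order.

1. Let $L$ be a power of two with $n^2\le L\le n^{O(1)}$, large enough to serve as the number of maps in Lemma 5 for error $n^{-2}$ and every allowed $d$. Put
$$\beta=\frac1{\log L},\quad b=\Big\lceil\frac{\ell}{\log n}\Big\rceil,\quad H=48\ell,\quad N=Ln^3,\quad \eta=\frac{2^{-\ell}}{(H+4)(2L+1)^H}.$$
Then $\log(1/\eta)=O(\ell^2)$.

2. Let $t=\ell^{O(1)}$ be the degree in (T5) for size $N^2$ and error $\eta$. Put $\lambda_1=\lceil\log(2(N+1)^t/\eta)\rceil$. Take $e_1$ from Lemma 4 with parameters $(2t,\lambda_1)$. Its seed length $d_1$ and its entropy requirement are $\ell^{O(1)}$.

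3. Apply Lemma 5 with length $d_1$ and error $\beta$. This gives *column seeds* $s_1(x),\dots,s_R(x)$, with $n\le R\le n\ell^{O(1)}\le n^2$. Put $\rho=\log(4R)$.

4. In case (a), put $D=0$. In case (b), put $D=t+H\rho D_0$, where $D_0$ is the degree in (T6) for $R$ and $\eta$. Then $D\le\sqrt n\,\ell^{O(1)}$.

5. Put $\lambda_2=2D(d_1+\lambda_1+1)+\lambda_1+m$. Take $e_2$ from Lemma 4 with parameters $(bm,\lambda_2)$. Its seed length $d_2$ and its entropy requirement are at most $(D+1)\ell^{O(1)}$.

6. Apply Lemma 5 with length $d_1+d_2$ and error $n^{-2}$. This gives *row seeds* $(r_j(x),r'_j(x))\in\{0,1\}^{d_1}\times\{0,1\}^{d_2}$ for $j\in[L]$.

Finally, let $p\in[0,1]$ be the largest multiple of $2^{-\rho}$ for which $\pi:=(1-p)^R\ge2\ell/L$. Since $2^{-R}<1/L$, we have $p<1/2$. Maximality gives
$$2\ell/L>(1-p-2^{-\rho})^R\ge\pi\Big(1-\frac1{2R}\Big)^R\ge\pi/2.$$
Hence
$$2\ell/L\le\pi\le4\ell/L.\tag{1}$$

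### 4.2 Definition of $F(x,y)$

Form a table with $L$ rows and $R$ columns. Cell $(j,i)$ holds the $\rho$ bits
$$z_{j,i,h}=e_1\big(y,r_j(x),(j,i,h,0)\big)\oplus e_1\big(y,s_i(x),(j,i,h,1)\big),\qquad h\in[\rho].$$
The table has at most $N$ bits, so the labels can be encoded injectively in $\lambda_1$ bits.

A cell *vetoes* if its bits, read as an integer, are less than $p2^\rho$. A row *survives* if none of its cells vetoes. Let $\Sigma$ be the set of surviving rows. Let $J(\Sigma)$ consist of the first $b$ elements of $\Sigma$, or all of them if there are fewer.

Define
$$u_j=\big(e_2(y,r'_j(x),(j,h))\big)_{h\in[m]},\qquad u_J=\bigoplus_{j\in J}u_j,\qquad F(x,y)=u_{J(\Sigma)}.$$
This takes time $\mathrm{poly}(n)$.

### 4.3 Good strings $x$

Fix a $\kappa$-source $Y$. Let $\Phi$ be the set of all products of at most $2D$ functions $y\mapsto(-1)^{e_1(y,s,a)}$, over all seeds $s$ and labels $a$. It contains the constant 1, and
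$$|\Phi|\le2^{2D(d_1+\lambda_1+1)}.$$

Let $T_1$ be the set $T(Y,1)$ for $e_1$. Let $T_2$ be the union over $\varphi\in\Phi$ of the sets $T(Y,\varphi)$ for $e_2$. Both have density at most $2^{-\lambda_1}\le n^{-2}/4$. Neither depends on $x$.

Given $x$, we use the following terms.

- Row $j$ is *good* if $r_j(x)\notin T_1$ and $r'_j(x)\notin T_2$.
- Column $i$ is *good* if $s_i(x)\notin T_1$.
- A cell is *good* if its row or its column is good.
- The string $x$ is *good* if at most $L/n^2$ rows and at most $\beta R$ columns are bad.

By Lemma 5, the number of bad strings $x$ is at most $2^{C_1d_1}+2^{C_1(d_1+d_2)}\le2^\kappa$.

Fix a good $x$ for the rest of the proof. From now on $\mathbb E$ is over $Y$, while $\mathbb E_U$ is over a uniformly random table. Lemma 4 gives two properties.

**(P1)** Every nonempty parity of at most $t$ bits from good cells has bias at most $2^{-\lambda_1}$.

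Such a parity is a sum of at most $2t$ values of $e_1$ with distinct labels, and one of their seeds lies outside $T_1$.

**(P2)** Let $J$ be a set of at most $b$ rows that contains a good row, and let $\tau\in\{0,1\}^m$ be nonzero. Let $\chi$ be a $\pm1$ character on at most $D$ table bits, from good or bad cells. Then
$$\big|\mathbb E\big[\chi(z)(-1)^{\langle\tau,u_J\rangle}\big]\big|\le2^{-\lambda_2}.$$

Here $\chi(z)$, as a function of $y$, belongs to $\Phi$. Also $\langle\tau,u_J\rangle$ is a sum of at most $bm$ values of $e_2$ with distinct labels, and one of their seeds lies outside $T_2$.

### 4.4 The election

Let $G$ be the set of rows in which no *good* cell vetoes. Then $\Sigma\subseteq G$. Every good row of $G$ lies in $\Sigma$, because all its cells are good.

Call a set of rows *typical* if it has at most $H$ elements, at least one good row, and fewer than $b$ bad rows. If $G$ is typical, then $J(\Sigma)$ contains a good row.

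First consider a uniform table. The events $j\in G$ are then independent. For a good row the probability is $\pi$. For a bad row, by (1), it is at most
$$\pi^{1-\beta}\le\pi L^\beta=2\pi\le8\ell/L.$$
Therefore each of the three ways of being atypical has probability at most $2^{-\ell}$:

- $G$ has no good row with probability at most $(1-2\ell/L)^{L/2}\le e^{-\ell}$.
- $G$ has at least $b$ bad rows with probability at most $(8\ell/n^2)^b\le n^{-b}$.
- $G$ has more than $H$ rows with probability at most $\binom LH(8\ell/L)^H\le(8e\ell/H)^H\le2^{-H}$.

Now return to the real table. For a set $G_0$, let $f=f_{G_0}$ be the indicator of $G=G_0$. It depends only on bits from good cells. Writing each veto predicate as a DNF gives a circuit for $f$ of depth at most 4 and size at most $N^2$.

Take $f^\pm$ from (T5), as polynomials in those same bits. Each has at most $(N+1)^t$ nonzero Fourier coefficients. Each coefficient has absolute value at most $\mathbb E_U|f^\pm|\le2$. So (P1) gives
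$$|\mathbb Ef^\pm-\mathbb E_Uf^\pm|\le2(N+1)^t2^{-\lambda_1}\le\eta.$$
Consequently
$$\mathbb E[f^+-f^-]\le3\eta\qquad\text{and}\qquad\mathbb Ef\ge\mathbb E_Uf-2\eta.\tag{2}$$

There are at most $(L+1)^H$ typical sets. Summing the second inequality over them gives
$$\Pr[G\text{ is not typical}]\le3\cdot2^{-\ell}+2\eta(L+1)^H\le4\cdot2^{-\ell}.\tag{3}$$

### 4.5 Proof of (a)

Let $J$ be a fixed set of at most $b$ rows that contains a good row. By (P2) with $\chi=1$, (F2), and $\lambda_2\ge m$, every value of $u_J$ has probability at most $2^{1-m}$. Summing over all such $J$ and using (3),
$$\mathbb E\,\psi(F(x,Y))\le4\cdot2^{-\ell}+\sum_J\mathbb E\,\psi(u_J)\le4\cdot2^{-\ell}+2(L+1)^b\,\mathbb E\,\psi(U).$$
Since $L=n^{O(1)}$ and $b\log n\le2\ell$, we have $2(L+1)^b\le2^{c\ell}$. ∎

### 4.6 Proof of (b)

Fix $\tau\ne0$. Call a pair $(G_0,\Sigma_0)$ *admissible* if $G_0$ is typical and $\Sigma_0$ is a subset of $G_0$ containing all its good rows. There are at most $(2L+1)^H$ admissible pairs. The corresponding events $(G,\Sigma)=(G_0,\Sigma_0)$ partition the event that $G$ is typical.

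Fix an admissible pair, and let $I$ be the indicator of its event. Let $\nu_j$ be the indicator that row $j$ survives. Then $I=fg$, where
$$f=f_{G_0},\qquad g=\prod_{j\in\Sigma_0}\nu_j\prod_{j\in G_0\setminus\Sigma_0}(1-\nu_j).$$

Each $\nu_j$ is the NOR of $R$ veto predicates, and each predicate has degree at most $\rho$. Replace each $\nu_j$ in $g$ by its approximation from (T6). This gives a polynomial $q$ of degree at most $H\rho D_0$. On *every* table it satisfies
$$0\le q\le1\qquad\text{and}\qquad|g-q|\le H\eta.$$

Put $P=f^+q$, which has degree at most $D$. Pointwise,
$$|I-P|\le f\,|g-q|+(f^+-f)\,q\le H\eta+(f^+-f^-).$$
By (2),
$$\mathbb E|I-P|\le(H+3)\eta.\tag{4}$$

The polynomial $P$ has at most $(N+1)^D$ nonzero Fourier coefficients. Each has absolute value at most $\mathbb E_U|P|\le\mathbb E_Uf^+\le2$. The fixed set $J=J(\Sigma_0)$ contains a good row, so (P2) applies to every character in $P$. This gives
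$$\big|\mathbb E\big[P\cdot(-1)^{\langle\tau,u_J\rangle}\big]\big|\le2(N+1)^D2^{-\lambda_2}\le\eta.\tag{5}$$
The last step uses $N+1\le2^{\lambda_1}$, $\lambda_2\ge(D+1)\lambda_1$ and $2^{1-\lambda_1}\le\eta$.

When $I=1$ we have $F(x,Y)=u_J$. So (4) and (5) give
$$\big|\mathbb E\big[I\cdot(-1)^{\langle\tau,F(x,Y)\rangle}\big]\big|\le(H+4)\eta.$$
Summing over admissible pairs and adding (3),
$$\big|\mathbb E(-1)^{\langle\tau,F(x,Y)\rangle}\big|\le(2L+1)^H(H+4)\eta+4\cdot2^{-\ell}=5\cdot2^{-\ell}.\qquad∎$$

## 5. Proof of Theorem 3

Apply Theorem 6(b) with $\ell'=2\ell+4$ in place of $\ell$, and with $m=\ell$. For large $C$ we have $k\ge\kappa+\ell'$.

*Strongness in $X$.* The source $X$ takes an exceptional value with probability at most $2^{-\ell'}$. For every other $x$, (F2) shows that $F(x,Y)$ is within $5\cdot2^{\ell/2-\ell'}\le2^{-\ell-1}$ of uniform. The total error is at most $2^{-\ell}$.

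*Strongness in $Y$.* We use the standard argument. Fix $\tau\ne0$. For every $\kappa$-source $Y'$ independent of $X$, the bit $\langle\tau,F(X,Y')\rangle$ has bias at most $6\cdot2^{-\ell'}$. So, for each choice of sign, fewer than $2^\kappa$ strings $y$ satisfy
$$\pm\,\mathbb E_X(-1)^{\langle\tau,F(X,y)\rangle}>6\cdot2^{-\ell'}.$$
Otherwise we could take $Y'$ uniform on those strings.

Over all $\tau$ and both signs, this excludes at most $2^{\kappa+\ell+1}$ strings. They have probability at most $2^{-\ell-1}$ under $Y$. For every other $y$, (F2) shows that $F(X,y)$ is $2^{-\ell-1}$-close to uniform. ∎

## 6. The protocols

It suffices to obtain error $O(2^{-\ell})$, since we can then increase $\ell$ by a constant.

### 6.1 Ingredients

With $c$ from Theorem 6, put
$$g=c\ell,\qquad\delta=2^{-2g-\ell},\qquad v=\lceil\log(n/\delta)\rceil=O(\ell).$$
Every extractor in the following list has error at most $\delta$.

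- $\mathsf{nm}$ is the extractor of (T4) with $2v$ output bits and seed length $d=O(\ell)$. By lowering its error, we make $d$ at least the seed length of the first extractor in (T1).
- $\mathsf{Key}$ is a strong extractor from (T1) for entropy $k-2d-3v-\log(1/\delta)=k-O(\ell)$. Its seed length is $\sigma=O(\ell^2)$. The two choices in (T1) give the two parameter settings of Theorem 1.
- $\mathsf{Seed}$ and $\mathsf{Conf}$ are strong extractors from (T1) with $d$-bit seeds, ignoring any surplus seed bits. Their output lengths are $\sigma$ and $v$ respectively. They need entropy $O(\ell^2)$.
- $\mathsf{MAC}_{(K_0,K_1)}(M_1,\dots,M_r)=K_0+\sum_{i=1}^rM_iK_1^i$ over $\mathbb F_{2^v}$. Messages have a fixed number $r\le n$ of blocks. With a uniform key, after seeing at most one tag, one can tag a new message correctly with probability at most $n2^{-v}\le\delta$.

### 6.2 Proof of Theorem 1

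Take $F$ and $\kappa$ from Theorem 6(a) with $m=d$. This is allowed because $d\le\ell^2$ for large $n$.

**The protocol.** Primes denote received values.

1. Alice sends $A=F(W,X)$.
2. Bob computes $S=\mathsf{Seed}(Y,A')$ and $B=F(W,Y)$. He sends $S$, $B$ and the tag $T=\mathsf{MAC}_{\mathsf{nm}(W,A')}(S,B)$.
3. Alice rejects unless $T'=\mathsf{MAC}_{\mathsf{nm}(W,A)}(S',B')$. If the test passes, she sends $\mathsf{Conf}(W,B')$ and outputs $\mathsf{Key}(W,S')$.

Bob outputs $\mathsf{Key}(W,S)$ if he receives $\mathsf{Conf}(W,B)$, and rejects otherwise. Missing or malformed messages cause rejection.

Correctness is immediate, and the communication is $\sigma+O(\ell)$. We may assume that Eve is deterministic. Since $A$ depends on no earlier message, we may also assume that she sees $A$ before acting.

**Step 1: a guarded execution.** For the analysis, add two rules.

- Alice rejects unless Bob has already answered the unmodified $A$ and she receives his answer unmodified.
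- Bob rejects the third message unless Alice has already accepted.

The real and guarded executions coincide unless one of the following occurs in the guarded execution.

- **Forge:** Alice's tag test passes, but the first rule makes her reject.
- **Guess:** Bob receives $\mathsf{Conf}(W,B)$ when Alice has not accepted.

In the guarded execution, Eve learns nothing beyond $A$ before she activates Bob. So $A'=\theta(A)$ for a fixed function $\theta$, which we define arbitrarily where she never activates him. The whole guarded execution is determined by $(W,A,S,B)$. Let $\Psi(W,A,S,B)$ be the indicator of "Forge or Guess". It is defined for arbitrary values of its arguments.

**Step 2: uniform challenges.** Let $\tilde A,\tilde B$ be uniform and independent of each other and of $(W,Y)$. We claim that
$$\mathbb E\,\Psi\big(W,\tilde A,\mathsf{Seed}(Y,\theta(\tilde A)),\tilde B\big)\le5\delta.\tag{6}$$

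Fix the value of $Y$. Let $\theta^*$ be a fixed-point-free map that agrees with $\theta$ wherever $\theta(a)\ne a$. The event Forge is determined by $\tilde A$, $\tilde B$, $\mathsf{nm}(W,\theta^*(\tilde A))$ and $K=\mathsf{nm}(W,\tilde A)$.

By non-malleability, replacing $K$ by an independent uniform key changes the probability of Forge by at most $\delta$. Eve then sees at most one tag under $K$. Forge requires a valid tag on a message that has not been tagged under $K$. So Forge has probability at most $2\delta$.

Until Alice accepts, Eve's view is determined by $\tilde A$, $\tilde B$ and $\mathsf{nm}(W,\theta(\tilde A))$. By (F1), $\mathsf{Conf}(W,\tilde B)$ is $2\delta$-close to uniform jointly with these. So Guess has probability at most $2\delta+2^{-v}\le3\delta$. This proves (6).

**Step 3: the real challenges.** Call a pair $(a,s)$ *heavy* if $\Pr[\mathsf{Seed}(Y,a)=s]\ge2^{-\sigma-\ell}$. For a heavy pair,
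$$Y_{a,s}=\big(Y\mid\mathsf{Seed}(Y,a)=s\big)$$
is a $\kappa$-source, provided $C$ is large.

Call $w$ *good* if the inequality of Theorem 6(a) holds with first argument $w$ for the source $X$ and for every heavy $Y_{a,s}$. At most $(1+2^{d+\sigma})2^\kappa$ strings are not good. For large $C$, therefore, $W$ is good except with probability $2^{-\ell}$.

Fix a good $w$. Then $A=F(w,X)$ is independent of $Y$. Define
$$h_w(a)=\mathbb E\,\Psi\big(w,a,\mathsf{Seed}(Y,\theta(a)),U\big).$$
Given $A=a$, the pair $(\theta(a),S)$ is heavy except with probability $2^{-\ell}$. Given also such a value $S=s$, the string $B$ is distributed as $F(w,Y_{\theta(a),s})$. Applying Theorem 6(a) and averaging over $s$ gives
$$\mathbb E[\Psi\mid W=w,A=a]\le\min\{1,2^gh_w(a)\}+5\cdot2^{-\ell}.$$

Apply Theorem 6(a) again, to the source $X$ and the function $\psi=\min\{1,2^gh_w\}$. This gives
$$\mathbb E[\Psi\mid W=w]\le2^{2g}\,\mathbb E\,h_w(U)+9\cdot2^{-\ell}.$$
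Averaging over $w$ and using (6),
$$\mathbb E\,\Psi\le2^{2g}\cdot5\delta+10\cdot2^{-\ell}=15\cdot2^{-\ell}.$$
It now suffices to prove robustness and secrecy for the guarded execution.

**Step 4: the key.** Put $S^*=\mathsf{Seed}(Y,A)$. In the guarded execution, a party accepts only if $\theta(A)=A$, and its key is then $\mathsf{Key}(W,S^*)$. So robustness is perfect.

Let
$$\Lambda=\big(A,\ B,\ \mathsf{nm}(W,A),\ \mathsf{Conf}(W,B)\big),$$
which has $2d+3v$ bits. If $\theta(A)\ne A$, both parties reject. If $\theta(A)=A$, Eve's view and both decisions are functions of $(S^*,\Lambda)$. So secrecy follows if $\mathsf{Key}(W,S^*)$ is $O(2^{-\ell})$-close to uniform jointly with $(S^*,\Lambda)$.

Fix a good $w$. Let $\Delta_w(a)$ be the statistical distance between $(\mathsf{Seed}(Y,a),F(w,Y))$ and $(U,F(w,Y))$. Since $F(w,Y)$ has only $d$ bits, (F1) gives $\mathbb E\,\Delta_w(U)\le2\delta$. By Theorem 6(a),
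$$\mathbb E\,\Delta_w(F(w,X))\le2^{g+1}\delta+4\cdot2^{-\ell}\le5\cdot2^{-\ell}.$$
As $A$ is independent of $Y$ given $W$, the tuple $(S^*,W,A,B)$ is $6\cdot2^{-\ell}$-close to $(U,W,A,B)$.

The string $\Lambda$ is a function of $(W,A,B)$. With an independent uniform seed, (F1) shows that the output of $\mathsf{Key}$ is $2\delta$-close to uniform jointly with the seed and $\Lambda$. With the seed $S^*$, the distance is therefore at most $12\cdot2^{-\ell}+2\delta$. ∎

### 6.3 Proof of Theorem 2

Take $F$ from Theorem 3 with $\ell^3$ in place of $\ell$. Alice lets $A$ be the first $d$ bits of $F(W,X)$. Bob lets $S$ be the first $\sigma$ bits of $F(W,Y)$.

Given $W$, these strings are independent. So $(W,A,S)$ is $2\cdot2^{-\ell}$-close to $W$ together with two independent uniform strings. At a cost of $O(2^{-\ell})$ in the error, we may assume that $A$ and $S$ are such strings.

The parties run the protocol of [DW09].

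1. Alice sends $A$.
2. Bob sends $S$ and $\mathsf{MAC}_{\mathsf{nm}(W,A')}(S)$, and outputs $\mathsf{Key}(W,S)$.

Alice outputs $\mathsf{Key}(W,S')$ if the tag is valid under $\mathsf{nm}(W,A)$, and rejects otherwise.

Impose only the first rule of Step 1. By the argument for Forge in Step 2, this changes the execution with probability at most $2\delta$. In the guarded execution, every accepted key equals $\mathsf{Key}(W,S)$. Eve's view and both decisions are functions of $(A,\mathsf{nm}(W,\theta(A)),S)$. By (F1), the key is $2\delta$-close to uniform jointly with these. ∎

## 7. Two rounds require a two-source extractor

**Proposition 7.** Suppose an explicit two-round protocol has error $\varepsilon$ for a shared $k$-source and local $k'$-sources, and its first message has $a$ bits. Then there is an explicit two-source extractor for entropies $k+a+\log(1/\varepsilon)$ and $k'$, with error $2\varepsilon$ and output length equal to the key length.

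*Proof.* Say Alice speaks first. Let $M(w)$ be her message on input $(w,0^n)$. Let $E(w,y)$ be Bob's output on input $(w,y)$ when he receives $M(w)$. By correctness, he does not reject.

Let $W$ and $Y$ be independent sources with the stated entropies. By (F1), except with probability $\varepsilon$ over $\mu\sim M(W)$, the variable $W_\mu=(W\mid M(W)=\mu)$ is a $k$-source.

For such a $\mu$, run the protocol with shared source $W_\mu$, and let Eve replace the first message by the constant $\mu$. Bob always accepts and outputs $E(W_\mu,Y)$. By secrecy, this is $\varepsilon$-close to uniform. Averaging over $\mu$ completes the proof. ∎
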